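\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem_A}{Theorem A}
\newtheorem*{theorem_B}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\BB{\mathcal B}
\def\id{\mathrm{id}}
\def\SO{\mathrm{SO}}
\def\Conf{\mathrm{Conf}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Property (T) and area-preserving homeomorphisms]{Property (T) and Area-Preserving Homeomorphisms of the Sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

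\begin{abstract}
Let $G$ be a countable group with Kazhdan's property (T). We prove that every
action of $G$ on $S^2$ by area-preserving homeomorphisms factors through a
finite group. Consequently the same holds for every lattice in a simple Lie
group of higher rank, cocompact or not, acting on any compact surface. This is
the area-preserving Zimmer conjecture in dimension two, with no smoothness
hypothesis.

There are two main ingredients. A hyperbolic graph of curves, attached to a
random finite subset of the sphere, rules out pseudo-Anosov behavior. A
continuum limit of the Deligne--Mostow representations then supplies
finite-dimensional representations of $G$, which stand in for the missing
derivative.
\end{abstract}

\maketitle

\section{Introduction}\label{section:introduction}

Let $S$ be a compact connected surface. By an {\em area} on $S$ we mean a Borel
probability measure with full support and no atoms. A group action is
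{\em finite} if it factors through a finite group. Zimmer's conjecture
\cite{Zimmer_ICM} predicts that volume-preserving actions of higher rank
lattices on manifolds of small dimension are finite. It was formulated for
diffeomorphisms, and a basic question is how much of it survives for
homeomorphisms; see \cite{Fisher}. We answer this question for surfaces. The
essential case is the sphere, and there property (T) is all that is needed.

\begin{theorem_A}
Let $G$ be a countable group with property (T). Every action of $G$ on $S^2$ by
homeomorphisms preserving an area is finite.
\end{theorem_A}

The other surfaces reduce to the sphere.

\begin{theorem_B}
Let a countable group $G$ act on a compact connected surface $S$ by
homeomorphisms preserving an area. The action is finite in each of the
following cases:
\begin{enumerate}
\item $G$ has property (T), and its image in the mapping class group of $S$ is
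finite;
\item $G$ is a lattice in a connected simple Lie group with finite center and
real rank at least $2$.
\end{enumerate}
\end{theorem_B}

\subsection*{Smoothness}

For diffeomorphisms, Theorem B(2) is known. Polterovich \cite{Polterovich} and
Franks--Handel \cite{Franks_Handel} used distorted elements to treat
non-uniform lattices. Brown--Fisher--Hurtado \cite{BFH} proved the general
case, and Brown--Damjanovi\'c--Zhang \cite{BDZ} lowered the regularity to
$C^1$. Smooth actions of Kazhdan groups were first studied by Zimmer
\cite{Zimmer_Kazhdan}; see \cite{T26} for a recent account.

For homeomorphisms, Deroin--Hurtado \cite{Deroin_Hurtado} settled the case of
lattices acting on the circle. In higher dimensions there are results for
groups such as $\mathrm{SL}_n(\Z)$ which exploit torsion
\cite{Bridson_Vogtmann}, but these do not pass to subgroups of finite index.
Le Calvez--Tal \cite{Le_Calvez_Tal} carried much of the theory of Franks and
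Handel over to homeomorphisms. A torsion-free cocompact lattice, however, has
neither torsion nor distorted elements. Our proof uses neither.

\subsection*{Invariant sets}

Our starting point is the paper of Bavard, Calegari and Walker \cite{BCW}, who
bound translation length in the ray graph by the entropy of a smooth
representative, and ask whether smoothness can be dispensed with. The ray graph
\cite{Calegari_blog,Bavard} was introduced to study groups of planar
homeomorphisms with a compact invariant set. It sees only isotopy classes
relative to that set, and so needs no derivative.

An area-preserving action need not have any proper closed invariant set. We use
in its place a {\em random} finite set, which is invariant in law; the idea of
studying braids of random points comes from Gambaudo--Ghys
\cite{Gambaudo_Ghys}. Property (T) trivializes these braids for each fixed
number of points. The work lies in finding estimates that are uniform in the
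number of points, and that hold for an arbitrary homeomorphism. We do not
address the entropy conjecture of \cite{BCW}.

\subsection*{Outline}

In \S\ref{section:random} we show that the action is measurably profinite, so
that finite index subgroups have many invariant measures.

The first main step occupies \S\S\ref{section:graph}--\ref{section:pA}. We
attach to each finite set a uniformly hyperbolic graph of curves, a finite
version of the balanced curve graph of Jia--Webb \cite{Jia_Webb}. Property (T)
forces sublinear growth in these graphs, and it follows that no element of $G$
is pseudo-Anosov relative to a finite invariant set. In
\S\ref{section:trichotomy} we deduce that each element has order dividing $3$,
or has a power which displaces a large disk, or has a power which preserves
two disjoint disks.

The second main step occupies
\S\S\ref{section:homology}--\ref{section:polarization}. For an invariant
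measure of integer mass $k$ we construct a projective action of $G$ on a
Hermitian space with $k-1$ positive directions. Property (T) provides an
invariant positive subspace. For $k=3$ this gives a homomorphism to $\SO(3)$,
whose kernel has finite index. The elements of the kernel cannot displace a
large disk, and they have finite order if they preserve two disjoint disks. The
theorems follow in \S\ref{section:proof}.

\section{Random points}\label{section:random}

\begin{convention}\label{convention:G}
Until \S\ref{section:proof}, $G$ is a countable group with property (T), acting
on $S^2$ by orientation-preserving homeomorphisms which preserve an area $\mu$.
These hypotheses pass to subgroups of finite index. By \cite{Oxtoby_Ulam} we
may identify $S^2$ with the boundary of the unit cube and $\mu$ with normalized
Lebesgue measure. All PL objects have rational data, so there are countably
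many PL loops. Homeomorphisms are assumed to preserve orientation.
\end{convention}

We use the following standard facts \cite{BHV}. The group $G$ has finite
abelianization and a finite generating set $\Sigma$. There is $\kappa>0$ so that
every vector $v$ in every unitary representation is within
$\kappa\max_{s\in\Sigma}\|sv-v\|$ of an invariant vector. There are finitely
many classes of unitary representations in each finite dimension \cite{Wang}.
Every homomorphism $G\to\SO(3)$ has finite image \cite{Zimmer_Kazhdan}.

\subsection{Invariant sections}

The next lemma is known \cite{Adams_Spatzier,Anantharaman}. We include a proof
since we need it without ergodicity.

\begin{lemma}\label{lemma:section}
Let $G$ act on a standard probability space $X$, preserving the measure.
Suppose the action lifts to either
\begin{enumerate}
\item a measurable bundle of separable affine Hilbert spaces, acting by
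isometries between the fibers; or
\item a measurable principal $\Pi$-bundle, where $\Pi$ is an iterated extension
of countable free groups.
\end{enumerate}
Then the bundle has an invariant measurable section.
\end{lemma}
\begin{proof}
(1) Choose any section $\sigma$. For $t>0$ the positive definite kernel
$e^{-t\|x-y\|^2}$ assigns to each point $x$ of a fiber a unit vector $\xi_x$,
in a Hilbert space spanned by these vectors. The group acts unitarily on the
$L^2$ sections of the resulting bundle. For small $t$ the section $\xi_\sigma$
is almost invariant, and so it is close to an invariant section $\eta$. The sets
$\{x:|\ip{\eta}{\xi_x}|>1/2\}$ are bounded and equivariant. They are nonempty
over an invariant subset of $X$ whose measure tends to $1$ as $t\to0$. Their
circumcenters give an invariant section over that subset, and we exhaust $X$.

(2) By induction we may suppose $\Pi$ is free. Then $\Pi$ acts freely and
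properly by affine isometries on a Hilbert space. By (1) there is a
$G$-invariant, $\Pi$-equivariant map from the total space to this Hilbert
space. Pull back a Borel fundamental domain.
\end{proof}

Let $\Conf_n$ be the space of ordered $n$-tuples of distinct points of $S^2$,
where $n\ge3$, and fix $A_0\in\Conf_n$. A {\em marking} of $A\in\Conf_n$ is an
isotopy class of homeomorphisms $(S^2,A_0)\to(S^2,A)$ respecting the order.
Markings form a principal bundle for the pure mapping class group of
$(S^2,A_0)$, which is an iterated extension of free groups by the Birman exact
sequence. Thus:

\begin{corollary}\label{cor:marking}
For every $G$-invariant probability measure on $\Conf_n$ there is an
equivariant measurable choice of marking.
\end{corollary}

\subsection{The action is profinite}

\begin{lemma}\label{lemma:symmetric}
Let $m$ be an ergodic $G$-invariant probability measure on $\Conf_n$, and let
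$F$ be a group of permutations of the coordinates which preserves $m$. Then $F$
embeds in $\SO(3)$.
\end{lemma}
\begin{proof}
Let $\hat F$ be the preimage of $F$ in the mapping class group of $(S^2,A_0)$.
It acts on markings by precomposition, commuting with $G$, so it permutes the
invariant sections. By ergodicity the pure mapping class group permutes these
simply transitively. The stabilizer in $\hat F$ of one section therefore maps
isomorphically onto $F$. By Nielsen realization it is isomorphic to a finite
group of M\"obius transformations.
\end{proof}

Choose normal subgroups $G_1\supset G_2\supset\cdots$ of finite index in $G$,
cofinal among the subgroups of finite index.

\begin{proposition}\label{prop:profinite}
For $f\in L^1(\mu)$, the conditional expectations of $f$ on the
$G_j$-invariant sets converge to $f$ in $L^1$.
\end{proposition}
\begin{proof}
By the ergodic decomposition it suffices to show that for every ergodic
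invariant probability measure $m$, the system $X=(S^2,m)$ is an inverse limit
of finite $G$-sets.

Let $Y$ be the maximal distal factor of $X$. By the Furstenberg--Zimmer
structure theorem \cite{Glasner}, all relative powers of $X$ over $Y$ are
ergodic. If $X\ne Y$ then the diagonal is null in the relative square, so the
fifth relative power is a symmetric ergodic measure on $\Conf_5$. Since $S_5$
does not embed in $\SO(3)$, Lemma~\ref{lemma:symmetric} shows that $X$ is
distal. An ergodic distal action of a Kazhdan group is compact, by a theorem of
Chifan--Peterson and Ibarluc\'ia--Tsankov \cite{Ibarlucia_Tsankov}. So there is
an equivariant measure isomorphism $\psi:K/L\to X$, where $K$ is a compact
metrizable group acting faithfully on $K/L$, and $G$ has dense image in $K$.

Suppose the identity component $K^0$ is nontrivial. Then $K$ has a Lie quotient
with nontrivial identity component, in which a finite index subgroup of $G$ is
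dense. That component has no quotient $S^1$ or $\SO(3)$, so it has a simple
quotient of rank at least $2$. By the structure theory of compact connected
groups, $K^0$ contains a finite cover of this simple group. Hence $K$ contains
$F=(\Z/3)^2$. Choose a finite $F$-invariant set $\{x_1,\dots,x_n\}\subset K/L$
on which $F$ acts faithfully. For Haar random $k\in K$, the law of
$(\psi(kx_1),\dots,\psi(kx_n))$ is an ergodic measure on $\Conf_n$ preserved by
$F$. This contradicts Lemma~\ref{lemma:symmetric}. Thus $K$ is profinite.
\end{proof}

\section{The balanced curve graph}\label{section:graph}

\begin{definition}
Let $A\subset S^2$ have $n\ge40$ points, where $20$ divides $n$. A simple
closed curve in $S^2-A$ is {\em balanced} if it has at least $n/20$ points of
$A$ on each side. The graph $\BB(A)$ has a vertex for each isotopy class of
balanced curves, and an edge for each pair of classes with disjoint
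representatives. We write $d_A$ for its metric.
\end{definition}

\subsection{Uniform hyperbolicity}

The following proof adapts the bicorn method of \cite{Przytycki_Sisto}.

\begin{proposition}\label{prop:hyperbolic}
There is a universal constant $C$ so that every $\BB(A)$ is $C$-hyperbolic and
satisfies $d_A(a,b)\le C(1+i(a,b))$.
\end{proposition}
\begin{proof}
Give $A$ the uniform probability measure. For a finite graph $T\subset S^2-A$
let $M(T)$ be the largest mass of a complementary region, and call $T$
{\em essential} if $M(T)\le19/20$. Let $v(T)$ be the set of vertices with a
representative disjoint from $T$. We make three observations.
\begin{enumerate}
\item Adding an edge cuts at most one region in two, so it at worst halves $M$.
\item If $M(T)\ge1/20$ then $v(T)$ is nonempty.
\item If $T$ contains a connected essential subgraph $T'$, then $v(T)$ has
diameter at most $2$. Indeed, a balanced curve missing $T'$ lies in a
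complementary disk of $T'$, and the boundary of this disk, pushed inward, is
balanced.
\end{enumerate}

Represent vertices by geodesics in a hyperbolic metric on $S^2-A$. A
{\em piece} of a curve is a nonempty closed connected subset. We subdivide
curves into edges at all intersections and at the ends of the pieces in use.
Observation (3) applies to any essential union of two pieces, since two
disjoint arcs do not separate. Let $L(a,b)$ be the union of the sets
$v(a'\cup b')$, over pieces $a'\subset a$ and $b'\subset b$ with
$1/20\le M(a'\cup b')\le19/20$. It contains $a$ and $b$.

\medskip\noindent{\bf Step 1: connectivity.}
Start with such a pair. If $M(a'\cup b')\ge1/10$, add an edge to $a'$.
Otherwise remove an edge from $b'$; this is possible because $b'$ is not a
point. By (1) the inequalities on $M$ persist, and eventually $a'=a$.
Consecutive sets $v(a'\cup b')$ are nested and nonempty. So each point of
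$L(a,b)$ is joined to $a$ within $L(a,b)$ by jumps of length at most $2$.
Starting from $b$, there are $O(1+i(a,b))$ jumps.

\medskip\noindent{\bf Step 2: adjacent vertices.}
If $a$ and $b$ are equal or disjoint, an essential union of pieces contains one
of them. So $L(a,b)$ has diameter at most $3$.

\medskip\noindent{\bf Step 3: thin triangles.}
Let $c\in v(a'\cup b')$ be a point of $L(a,b)$, and let $d$ be a third vertex.
Shrink $a'$ and $b'$ one edge at a time to find pieces $a_0,b_0$ with
inessential union, and an edge $e$, so that $T_1=a_0\cup b_0\cup e$ is an
essential union of pieces. Then $c\in v(T_1)$. Grow a piece $d_0\subset d$ from
a point for as long as $a_0\cup d_0$ and $b_0\cup d_0$ are both inessential.
The next edge $e'$ makes one of them essential, say $T_2=a_0\cup d_0\cup e'$.

Each of $a_0,b_0,d_0$ is an arc or a point. Let $T$ be their union, and use
$\Z/2$ coefficients. The cycles lying in a union of two of the three span a
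subspace of codimension at most $1$ in $H_1(T)$. To see this, apply
Mayer--Vietoris to $(a_0\cup b_0)\cup d_0$: the reduced $0$-cycles in
$a_0\cap d_0$ and in $b_0\cap d_0$ span a subspace of codimension at most $1$
in $\tilde H_0((a_0\cup b_0)\cap d_0)$.

Each of the three pairwise unions has a complementary region of mass greater
than $19/20$. By Alexander duality, the intersection of these three regions
meets at most two complementary regions of $T$. So $M(T)\ge17/40$, and
$M(T_1\cup T_2)\ge17/160>1/20$. Hence $v(T_1)$ meets $v(T_2)$, and $c$ is
within distance $2$ of $L(a,d)$.

\medskip
The $1$-neighborhoods of the sets $L(a,b)$ are thus connected subgraphs which
are uniformly bounded for adjacent $a,b$, and which form uniformly thin
triangles. By the criterion of Masur--Schleimer and Bowditch
\cite[Proposition 3.1]{Bowditch}, $\BB(A)$ is uniformly hyperbolic.
\end{proof}

\subsection{Sublinear growth}

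\begin{proposition}\label{prop:sublinear}
Let $\nu$ be a $G$-invariant probability measure equivalent to $\mu$, and let
$g\in G$. Let $c$ be a PL simple closed curve with $\nu$-mass at least $1/4$ on
each side, and let $D,D'$ be sides of $c$, possibly equal. There is $C$ with
the following property, for all large $N$ and all $n\in20\Z$ sufficiently large
compared with $N$.

If $A$ consists of $n$ independent $\nu$-random points, then with probability
at least $1/2$ there are open disks $D=D_0,D_1,\dots,D_\ell=g^ND'$ with
$\ell\le CN^{2/3}$, so that consecutive disks are disjoint and each contains at
least $n/20$ points of $A$.
\end{proposition}
\begin{proof}
Throughout, $o(1)$ refers to $n\to\infty$ with $N$ fixed. For fixed $h\in G$,
choose a PL curve disjoint from $hc$, close and parallel to it, and transverse
to $c$. Proposition~\ref{prop:hyperbolic} gives a constant $C_h$, independent
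of $n$, so that $d_A(c,hc)\le C_h$ with probability $1-o(1)$.

Corollary~\ref{cor:marking} provides an equivariant vertex $\omega(A)$ of
$\BB(A)$. Put $\Phi(A)=d_A(c,\omega(A))$, or $\Phi(A)=0$ if $c$ is not
balanced. With probability $1-o(1)$ we have
$\Phi(h^{-1}A)=d_A(hc,\omega(A))$. Apply property (T) to the function
$e^{it\Phi}$. There is $C_1$, independent of $n$, so that for all $h\in G$ and
$t>0$,
$$\|e^{it\Phi\circ h}-e^{it\Phi}\|_2\le C_1t+o(1).$$
If $|x|\ge R$, the average of $|e^{itx}-1|^2$ over $t\in[0,2/R]$ is at least
$1$. Hence
$$\Pr\big(|\Phi\circ h-\Phi|\ge R\big)\le(2C_1/R)^2+o(1).$$

Take $R=N^{2/3}$, and sum over $h=g^{-j}$ for $1\le j\le N$. With probability
$1-O(N^{-1/3})-o(1)$, all the distances $d_A(g^jc,\omega(A))$ are within $R$ of
$\Phi(A)$, and consecutive curves $g^jc$ are at distance at most $C_g$. By
hyperbolicity, a geodesic from $c$ to $g^Nc$ lies within $O(\log N)$ of the
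curves $g^jc$. So it stays at distance at least $\Phi(A)-R-O(\log N)$ from
$\omega(A)$. It also passes within $\Phi(A)+R/2-d_A(c,g^Nc)/2+O(1)$ of
$\omega(A)$. Therefore $d_A(c,g^Nc)=O(N^{2/3})$.

Let $c'$ be a PL curve parallel to $g^Nc$, disjoint from it, and transverse to
$c$. With probability $1-o(1)$ the set $A$ meets every component of
$S^2-(c\cup c')$, and then $c$ and $c'$ are in minimal position. If they
intersect, they are simultaneously geodesic for some hyperbolic metric on
$S^2-A$. So in any case a path in $\BB(A)$ is realized by actual curves
$c,\dots,c',g^Nc$, consecutive ones being disjoint. Disjoint curves have a pair
of disjoint sides, and the two sides of one curve are disjoint. This gives the
disks.
\end{proof}

\section{No pseudo-Anosov braids}\label{section:pA}

\begin{theorem}\label{theorem:no_pA}
No element of $G$ is isotopic to a pseudo-Anosov map relative to a finite
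invariant set.
\end{theorem}

Suppose that $g\in G$ is isotopic relative to $O$ to a pseudo-Anosov map $\phi$
with stretch factor $\lambda$. We shall contradict
Proposition~\ref{prop:sublinear}. The argument is modeled on the use of
pseudo-Anosov maps in \cite{BHW}, and the pseudometrics below come from
Handel's global shadowing \cite{Handel}.

\subsection{Horizontal and vertical sets}

Let $\pi:\HH^2\to S^2$ be the universal cover of the orbifold with a cone point
of order $3$ at each point of $O$. The invariant foliations lift to foliations
whose singularities have at least three prongs. Their transverse measures
define pseudometrics $d^u$ and $d^s$, which vanish along stable and unstable
leaves respectively. A lift of $\phi$ multiplies these by $\lambda$ and
$\lambda^{-1}$, and $d^u+d^s$ is a proper metric.

After passing to a power, some lift $\tilde\phi$ fixes a regular point $p$ and
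the four half-leaves at $p$. The leaves $\ell^u,\ell^s$ through $p$ are
nonsingular. The corresponding lift $\tilde g$ is at bounded distance from
$\tilde\phi$. Summing geometric series gives $C$ so that, for $n\ge0$,
\begin{equation}\label{eq:shadow}
d^u(\tilde\phi^{-n}\tilde g^nx,x)\le C,\qquad
d^s(\tilde g^nx,\tilde\phi^nx)\le C,
\end{equation}
and similarly in backward time. The limits
$$\Delta^u(x,y)=\lim\lambda^{-n}d^u(\tilde g^nx,\tilde g^ny),\qquad
\Delta^s(x,y)=\lim\lambda^{-n}d^s(\tilde g^{-n}x,\tilde g^{-n}y)$$
converge uniformly. They are continuous pseudometrics, invariant under the deck
group, and within $2C$ of $d^u$ and $d^s$. Put $\Delta=\Delta^u+\Delta^s$.

Choose two nonsingular stable leaves crossing $\ell^u$ far from $p$, one on
each side. Let $L^\pm$ be the closed half-planes they bound which miss $p$.
Define $B^\pm$ in the same way from unstable leaves crossing $\ell^s$. If the
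leaves are far enough out then the four half-planes are disjoint, since there
are no arbitrarily large rectangles without singularities. We can also arrange
that $\tilde gL^\pm\subset L^\pm$ and $\tilde g^{-1}B^\pm\subset B^\pm$, that
$d^s(p,B^\pm)>C+1$, and that $d^u(p,L^\pm)>C+1$.

A path in $\HH^2$ is {\em horizontal} if it joins $L^+$ to $L^-$ and misses
$B^\pm$. It is {\em vertical} if it joins $B^+$ to $B^-$ and misses $L^\pm$. A
subset of $S^2$ is horizontal or vertical if it contains the projection of such
a path. Then:
\begin{itemize}
\item $g$ takes horizontal sets to horizontal sets;
\item $g^{-1}$ takes vertical sets to vertical sets;
\item every horizontal set meets every vertical set.
\end{itemize}

\begin{lemma}\label{lemma:stretch}
Let $\alpha$ be a path in $\HH^2$ with endpoints $x,y$.
\begin{enumerate}
\item If $\Delta^u(x,y)>0$ then $g^n\pi\alpha$ is horizontal for large $n$. If
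$\Delta^s(x,y)>0$ then $g^{-n}\pi\alpha$ is vertical for large $n$.
\item For each $\delta>0$ there is $n_0$, independent of $\alpha$, so that if
$\Delta(x,y)\ge\delta$ then $g^{n_0}\pi\alpha$ is horizontal or
$g^{-n_0}\pi\alpha$ is vertical.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose $\Delta^u(x,y)>0$. After applying a power of $\tilde g$, we may
assume $d^u(x,y)$ is very large. The deck translates of $\ell^s$ are dense. So
after a deck transformation $\ell^s$ separates $x$ from $y$, and is at
$d^u$-distance more than $C+1$ from each.

The stable foliation is a product near any compact segment of $\ell^s$. Hence
some nonsingular stable leaf $\ell$, which crosses $\ell^u$ close to $p$,
separates $\ell^s$ from the $d^u$-ball of radius $C$ about $x$. By
\eqref{eq:shadow}, $\tilde g^nx$ lies beyond $\tilde\phi^n\ell$. For large $n$
it is therefore in the interior of $L^+$, say, and likewise $\tilde g^ny$ is in
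the interior of $L^-$. By \eqref{eq:shadow} again, the image under $\tilde g^n$
of any compact set eventually misses $B^\pm$. The other case is symmetric.

(2) Pass to the shortest initial subpath whose endpoints have
$\Delta(x,y)=\delta$. A deck transformation moves it into a fixed compact set
$Z$. For a given pair $(x,y)$, the choices in (1) work for all nearby pairs and
all paths in $Z$ joining them. Now use compactness.
\end{proof}

\subsection{Proof of Theorem~\ref{theorem:no_pA}}

The pseudometric $\Delta$ descends to a continuous pseudometric on $S^2$. This
is not identically zero, since $\Delta(x,\cdot)$ takes uncountably many values
and the deck group is countable. So there are nonempty open sets
$V_1,\dots,V_{100}\subset S^2$ at mutual distance at least some $\delta>0$. By
Proposition~\ref{prop:profinite}, some $G_j$ preserves a probability measure
$\nu$ equivalent to $\mu$ which gives mass less than $1/50$ to each $V_i$, and
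also to the complement of their union. Replace $G$ by $G_j$, and $g$ by a power
lying in $G_j$ for which $n_0=1$.

There are arbitrarily short paths whose endpoints have $\Delta^u>0$, and
likewise for $\Delta^s$. Choose a PL curve $c$, with $\nu$-mass at least $1/4$
on each side, which misses the projection of one path of each kind. By
Lemma~\ref{lemma:stretch}(1) there are $j_0$ and sides $D,D^*$ of $c$ so that
$g^{j_0}D$ is horizontal and $g^{-j_0}D^*$ is vertical. Let $D'$ be the side
opposite $D^*$.

Apply Proposition~\ref{prop:sublinear} to $g^{-1}$ with $N$ large. We obtain
$A$ and disks $D=D_0,\dots,D_\ell=g^{-N}D'$, where $2j_0+2\ell\le N$. By the
law of large numbers we may also assume that for $0\le j\le N$, the proportion
of $g^jA$ in each $V_i$, and outside their union, is less than $1/50$. Then
each $g^jD_i$ meets two of the sets $V_1,\dots,V_{100}$. So by
Lemma~\ref{lemma:stretch}(2), either $g^{j+1}D_i$ is horizontal or
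$g^{j-1}D_i$ is vertical.

Suppose $g^jD_i$ is horizontal, with $0\le j<N$. The disjoint disk $g^jD_{i+1}$
is not vertical, so $g^{j+2}D_{i+1}$ is horizontal. By induction
$g^{j_0+2\ell-N}D'$ is horizontal, and therefore so is $g^{-j_0}D'$. But this
set is disjoint from the vertical set $g^{-j_0}D^*$. \qed

\section{Displaced disks and invariant disks}\label{section:trichotomy}

We say that $g$ {\em displaces} a set $V$ if $gV\cap V=\emptyset$.

\begin{proposition}\label{prop:trichotomy}
Let $g$ be an area-preserving homeomorphism of $S^2$, no power of which is
pseudo-Anosov relative to a finite invariant set. Then one of the following
holds:
\begin{enumerate}
\item $g^3=\id$;
\item some power of $g$ displaces an open disk of area greater than $1/3$;
\item $g$ has infinite order, and some positive power preserves each of two
disjoint open disks.
\end{enumerate}
\end{proposition}

We use the following results. In the first four, $f$ is a homeomorphism which
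preserves a finite measure of full support and without atoms.

\begin{itemize}
\item[(F)] (Franks \cite{Franks}; see also \cite{BCL}.) Suppose $f$ is a
homeomorphism of the open annulus isotopic to the identity. Every rational
number between the rotation numbers of two periodic points is the rotation
number of a periodic point.

\item[(B)] (B\'eguin--Crovisier--Le Roux \cite{BCL}.) If such an $f$ has no
periodic points, then it has a single, irrational, rotation number. If this
lies in $(1/3,1/2)$, there is a properly embedded line $\gamma$ joining the
ends so that $\gamma,f\gamma,\dots,f^4\gamma$ are disjoint and are cyclically
ordered as for the rigid rotation.

\item[(L)] (Le Calvez \cite{Le_Calvez}.) If $f\ne\id$ is a homeomorphism of
$S^2$ with at least three fixed points, then it has a periodic point which is
not fixed.

\item[(K)] (Koropecki--Le Calvez--Nassiri \cite{KLN}.) Suppose $f$ is a
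homeomorphism of $\R^2$ preserving an open disk $V\ne\R^2$. If $f$ has a fixed
point on $\partial V$, then its prime end rotation number on $V$ is zero.

\item[(D)] Let $\hat f$ be a lift to the cylinder $S^1\times\R$ of a torus
homeomorphism isotopic to a nonzero power of the horizontal Dehn twist. Its
vertical rotation set is a closed interval, and every rational number in the
interior is realized by a periodic point of the torus
\cite{Doeff,Addas_Zanata}. If the interval is $\{0\}$, then $\hat f$ preserves
a continuum which separates the ends (Addas-Zanata--Garcia--Tal \cite{AGT}).
\end{itemize}

\begin{lemma}\label{lemma:continuum}
Let an area-preserving homeomorphism $g$ of $S^2$ fix distinct points
$a,b,y,y'$. Suppose $y$ and $y'$ lie in an invariant nonseparating continuum
$Z$ with empty interior. Then they have the same rotation number in the annulus
$S^2-\{a,b\}$.
\end{lemma}
\begin{proof}
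Let $V$ be the open disk $S^2-Z$. If $a,b\in V$, then $Z$ lifts
homeomorphically to the universal cover of the annulus, and the claim is clear.

Suppose $a\in Z$ and $b\in V$. Take the $q$-fold cover of the plane $S^2-\{a\}$
branched at $b$, for large $q$. The preimage $\hat V$ of $V$ is a disk. One
lift of $g$ fixes the preimages of $y$, and one fixes those of $y'$. By (K),
both have prime end rotation number zero on $\hat V$. They differ by a deck
transformation, which commutes with them, and a nontrivial deck transformation
has nonzero prime end rotation number. So the lifts are equal, and the rotation
numbers of $y$ and $y'$ are congruent modulo every large $q$.

Finally suppose $a,b\in Z$. By Brouwer's theorem $g$ has a fixed point
$w\in V$. Let $\mathrm{lk}$ denote the linking number of fixed points in the
plane $S^2-\{w\}$, for some isotopy from the identity to $g$. The previous case
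gives $\mathrm{lk}(y,a)=\mathrm{lk}(y',a)$ and
$\mathrm{lk}(y,b)=\mathrm{lk}(y',b)$. The rotation number of $y$ in
$S^2-\{a,b\}$ is $\mathrm{lk}(y,a)-\mathrm{lk}(y,b)$, for a suitable lift, and
likewise for $y'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:trichotomy}]
If $g$ has finite order then it is conjugate to a rotation. Unless $g^3=\id$,
some power rotates by a fraction of a turn in $(1/3,1/2]$, and so displaces a
half-open sector of area greater than $1/3$. This contains a closed disk of
area greater than $1/3$, and a small neighborhood of that disk gives (2).

Let $g$ have infinite order. By the theorems of Lefschetz and Brouwer it has at
least two fixed points. If it has no other periodic points, apply (B) to a
suitable power $f$. The half-open sector from $\gamma$ to $f\gamma$ is
displaced by $f$. It and its next two images cover the annulus, with an open
overlap. So its area exceeds $1/3$, and (2) holds again.

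From now on $g$ has at least three periodic points, and we pass to powers
freely. Relative to any finite invariant set, some power of $g$ is isotopic to
a multitwist. Otherwise the Nielsen--Thurston decomposition of a power has a
pseudo-Anosov piece. Keeping the marked points in this piece, and one from each
complementary disk, we would obtain a pseudo-Anosov class.

\medskip\noindent{\bf Step 1: four points with a twist.}
We may assume $g$ has three fixed points. By (L) it has a periodic orbit which
is not fixed. Relative to all these points $g$ has infinite order, since a
finite order class fixing three marked points is trivial. So a power is a
nontrivial multitwist. Choose a twist curve. On each side of it choose two
marked points which lie in different directions from the adjacent piece. We
obtain an annulus $S^2-\{a,b\}$ containing two fixed points with different
rotation numbers.

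By (F), after passing to a power this annulus contains fixed points
$y_1,\dots,y_4$ with distinct rotation numbers, and $g$ is a multitwist relative
to all six points. The twist curves which separate $a$ from $b$ are nested. The
rotation numbers of two points differ by the sum of the exponents of those
curves that lie between them. So the $y_i$ are in different regions between
these curves, and we number them in order. Relative to $\{y_1,\dots,y_4\}$, the
map $g$ is then a nonzero power of the Dehn twist in a curve $\gamma$
separating $y_1,y_2$ from $y_3,y_4$.

\medskip\noindent{\bf Step 2: an invariant continuum.}
Take the torus double covering $S^2$, branched at the $y_i$. Let $\hat C$ be
the cylinder covering it in which the lifts of $\gamma$ are closed. Then $g$
has a lift $\hat g$ as in (D) which fixes the preimages of the $y_i$.

Suppose the vertical rotation set is not $\{0\}$. Then some periodic point $y$
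of $g$ has a lift with unbounded orbit. Relative to $\{y_1,\dots,y_4,y\}$, a
power of $g$ is isotopic to a multitwist. One of its curves becomes $\gamma$
when $y$ is forgotten, and we may represent the multitwist by a map fixing that
curve. The corresponding lift to $\hat C$ preserves every lift of the curve,
and so has bounded orbits. But it moves the lifts of $y$ in the same way as the
power of $\hat g$, a contradiction.

So by (D), $\hat g$ preserves a continuum separating the ends of $\hat C$.
Replacing this by the boundary of its upper complementary component, we may
assume it has empty interior. Its image $Z\subset S^2$ is an invariant
continuum with empty interior.

\medskip\noindent{\bf Step 3: conclusion.}
Suppose $Z$ does not separate $S^2$. By Lemma~\ref{lemma:continuum} it contains
at most one $y_i$. It then lies in an open disk containing at most one $y_i$.
The components of the preimage of this disk in $\hat C$ are disks, which is
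absurd. So $S^2-Z$ has at least two components. They are open disks, and they
are periodic because $g$ preserves area. This is (3).
\end{proof}

\section{Twisted homology of a measure}\label{section:homology}

\subsection{Hermitian forms of finite index}

The {\em index} of a Hermitian form is the largest dimension of a positive
definite subspace. If the index $p$ is finite, a {\em polarization} is a
positive definite subspace $P$ of dimension $p$. For an orthonormal basis $e_i$
of $P$ put
$$\|v\|_P^2=2\sum_i|\ip{v}{e_i}|^2-\ip{v}{v}.$$
This seminorm is obtained by changing the sign of the form on $P^\perp$, so
$|\ip vw|\le\|v\|_P\|w\|_P$. The formula shows that the seminorms of two
polarizations are comparable, with a constant depending only on $p$ and on a
bound for the pairings between their orthonormal bases. The Hausdorff
completion is a {\em Pontryagin space}. Linear maps preserving the form extend
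to completions of the same index.

A nonnegative subspace projects injectively to $P$, and so has dimension at
most $p$. By a {\em flag} we mean a complete flag in a nonnegative subspace of
dimension $p$. We need two classical facts. Every isometry of a Pontryagin
space preserves a nonnegative subspace of dimension $p$ \cite{Bognar}. A
norm-bounded group of isometries preserves a polarization, since the
polarizations form a complete CAT(0) space \cite{Duchesne}.

\subsection{The space $H(\lambda)$}

Fix an integer $k\ge2$. A positive measure on $S^2$ is {\em admissible} if it
has mass $k$ and is either absolutely continuous, or finitely supported away
from all PL arcs with atoms of mass less than $1$.

Let $\lambda$ be finitely supported and admissible. The complement of its
support carries a unitary local system of rank one, with monodromy
$e^{2\pi i\lambda(x)}$ around each atom $x$. Let $H(\lambda)$ be the first
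homology with these coefficients. The intersection pairing, multiplied by
$\pm i$, is a nondegenerate Hermitian form. For the appropriate universal sign
{\em its index is $k-1$}, by Deligne--Mostow
\cite[Corollary 2.21]{Deligne_Mostow}. A homeomorphism $h$ induces an isometry
$H(\lambda)\to H(h\lambda)$, well defined up to a unit scalar.

Fix a basepoint $o$. A PL loop at $o$ is {\em neutral} if it is null-homologous
in its own image. Let $E$ be the free complex vector space on the neutral
loops. Such a loop has trivial monodromy, so a unit vector in the fiber at $o$
determines a map $E\to H(\lambda)$. It is onto, since $H(\lambda)$ is spanned
by commutators of standard generators. Perturbing one of two neutral loops to
be transverse to the other gives
\begin{equation}\label{eq:pairing}
\ip{\gamma}{\delta}_\lambda=i\sum_j\pm\exp\Big(2\pi i\int w_j\,d\lambda\Big).
\end{equation}
There is one term for each crossing, and $w_j$ is the winding number function
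of the loop which follows $\gamma$ to the crossing and returns along $\delta$.
These data do not depend on $\lambda$. The $w_j$ are locally constant off
$\gamma\cup\delta$, and are defined up to additive integer constants, which do
not affect \eqref{eq:pairing}. The number of terms and the size of the $w_j$
are bounded in terms of the number of segments of $\gamma$ and $\delta$.

Formula \eqref{eq:pairing} defines a Hermitian form on $E$ for every admissible
measure, and each pairing is continuous under weak convergence. For an open
disk $V$, let $E(V)$ be spanned by the neutral loops in $V$ based at a fixed
point of $V$, joined to $o$ by a fixed path. The form on $E(V)$ depends only on
the restriction of the measure to $V$. If $V$ and $V'$ are disjoint then $E(V)$
and $E(V')$ are orthogonal.

\begin{lemma}\label{lemma:index}
Let $\nu$ be admissible and absolutely continuous. Then $E$ has index $k-1$,
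and $E(V)$ has index at least $\lceil\nu(V)\rceil-1$.
\end{lemma}
\begin{proof}
A finite-dimensional positive subspace remains positive for nearby finitely
supported measures, so the index is at most $k-1$. Take a fine PL
triangulation, and concentrate the mass of each triangle at an interior point.
This does not change the pairings of loops in the $1$-skeleton, and these loops
span the homology for the new measure. So the index is $k-1$.

For $E(V)$, do the same in a PL disk in $V$ whose mass $t$ is not an integer
and satisfies $\lceil t\rceil=\lceil\nu(V)\rceil$. Replace the mass outside
this disk by one atom of mass $\lceil t\rceil-t$.
\end{proof}

We write $H(\nu)$ for the completion of $E$. It is a Pontryagin space of index
$p=k-1$.

\subsection{The key estimate}

Fix an absolutely continuous admissible $\nu$, and a polarization $P\subset E$.
Then $P$ is a polarization for all admissible measures near $\nu$. Let $F$ be a
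finite set of neutral loops, and $h$ a homeomorphism. The loops $hF$ define
classes in $H(\lambda)$, up to one common unit scalar, provided that $h$ is PL,
or that $\lambda$ is finitely supported off $hF$.

\begin{proposition}\label{prop:key}
Let $g$ be a homeomorphism preserving $\nu$, and let $\epsilon>0$. There are
neighborhoods $\mathcal N$ of $g$ and $\mathcal U$ of $\nu$ with the following
property. If $h,h'\in\mathcal N$ and $\lambda\in\mathcal U$, and the classes
$hF$ and $h'F$ are defined, then there is a unit scalar $c$ so that
$$\|h\gamma-c\,h'\gamma\|_P\le\epsilon\quad\text{in }H(\lambda),
\text{ for all }\gamma\in F.$$
\end{proposition}
\begin{proof}
The case of absolutely continuous $\lambda$ follows by approximation, so let
$\lambda$ be finitely supported. Moving its atoms slightly changes nothing, so
we may assume they miss the finitely many graphs which arise below. Enlarge $F$
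so that its span contains $P$, and let $T$ be the union of its loops. Constants
$C$ depend only on $k$.

\medskip\noindent{\bf Step 1: three translates.}
Work in a PL chart containing $T$. For a small vector $v$, let $\gamma^v$ be
$\gamma+v$, joined to $o$ by a segment. Move the $\nu$-mass of a
$2|v|$-neighborhood of $T$ out of that neighborhood. For the modified measure,
$\gamma^v$ and $\gamma$ have the same pairings. The modification changes the
pairings \eqref{eq:pairing} by $o(1)$, since the number of segments is bounded.
So $\gamma^v\to\gamma$ in $H(\nu)$ as $v\to0$.

Given a small $\eta>0$, we can therefore choose three generic translates $T^1$,
$T^2$, $T^3$ with no common point, whose loops satisfy
$\|\gamma^i-\gamma\|_P<\eta$. The translates $P^i$ of $P$ are polarizations
close to $P$.

\medskip\noindent{\bf Step 2: interpolation.}
The sets $S^2-T^i$ form an open cover. By the fragmentation theorem of
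Edwards--Kirby \cite{Edwards_Kirby}, if $\mathcal N$ is small then
$h^{-1}h'=\phi_1\phi_2\phi_3$, where $\phi_i$ is supported in $S^2-T^i$ and is
as close to the identity as we please. Put $h_i=h\phi_1\cdots\phi_i$. Then
$h_0=h$, $h_3=h'$, and $h_{i-1}=h_i$ on $T^i$.

\medskip\noindent{\bf Step 3: comparison.}
For $x$ in the span of $F$ and its three translates, let $J_ix\in H(\lambda)$
be the class of $h_ix$. Choose the phases successively so that
$J_{i-1}\gamma^i=J_i\gamma^i$ for all $\gamma\in F$. The pairing
$\ip{J_ix}{J_iy}$ equals the pairing of $x$ and $y$ for the measure
$h_i^{-1}\lambda$. If $\mathcal N$ and $\mathcal U$ are small, this measure is
as close to $\nu$ as we please. So consecutive terms in the sequence
$$J_0P,\quad J_0P^1=J_1P^1,\quad J_1P,\quad J_1P^2=J_2P^2,\quad J_2P,\quad
J_2P^3=J_3P^3,\quad J_3P$$
are polarizations of $H(\lambda)$ with bounded mutual pairings. All of their
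norms are thus comparable, with constant $C$. In any of them,
$$\|J_{i-1}\gamma-J_i\gamma\|\le\|J_{i-1}(\gamma-\gamma^i)\|
+\|J_i(\gamma-\gamma^i)\|\le C\eta.$$
Hence $\|h\gamma-c\,h'\gamma\|_{hP}\le C\eta$, and the norms of $hP$ and $h'P$
are $C$-comparable.

\medskip\noindent{\bf Step 4: a fixed norm.}
Run Steps 1--3 once with some $\eta_0$, and fix a PL map $h_*$ in the resulting
neighborhood of $g$. For $h$ in that neighborhood, the norms of $hP$ and $h_*P$
are $C$-comparable. By \eqref{eq:pairing}, the norms of $h_*P$ and $P$ are
comparable uniformly for $\lambda$ near $\nu$. Now run the argument again, in
smaller neighborhoods, with $\eta$ small compared with these constants.
\end{proof}

\subsection{The representation}

\begin{proposition}\label{prop:representation}
The homeomorphisms preserving $\nu$ have a projective representation $\rho_\nu$
by isometries of $H(\nu)$. Up to a common unit scalar, $\rho_\nu(g)F$ is the
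limit of $hF$ as PL maps $h$ tend to $g$.
\end{proposition}
\begin{proof}
Every homeomorphism of $S^2$ is a uniform limit of PL homeomorphisms. By
Proposition~\ref{prop:key} the limit exists, and it is compatible with
enlarging $F$. The pairings of $hF$ are those of $F$ for the measure
$h^{-1}\nu$, which tends to $\nu$. So we obtain a map $E\to H(\nu)$ preserving
the form, and this extends to $H(\nu)$.

Given $g$ and $g'$, take PL maps $h'_n\to g'$. Then take PL maps $h_n\to g$ so
that $h_nh'_nF$ is within $1/n$ of $\rho_\nu(g)h'_nF$, up to phase. Since
$h_nh'_n\to gg'$, the maps $\rho_\nu(g)\rho_\nu(g')$ and $\rho_\nu(gg')$ agree
up to a scalar. In particular $\rho_\nu(g)$ is invertible.
\end{proof}

By construction, $\rho_\nu(g)$ takes $E(V)$ into the closure of $E(gV)$.

\begin{lemma}[Displacement]\label{lemma:displacement}
Suppose $\rho_\nu(g)$ acts as a scalar on some polarization. Then $g$ displaces
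no open disk $V$ with $\nu(V)>1$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lemma:index} there is $x\in E(V)$ with $\ip xx>0$. If $V$ is
displaced then $\ip{\rho_\nu(g)x}{x}=0$. Write $x=x_++x_-$, with $x_+$ in the
polarization and $x_-$ orthogonal to it. The form is definite on each summand,
so
$$|\ip{\rho_\nu(g)x}{x}|\ge\ip{x_+}{x_+}-|\ip{x_-}{x_-}|=\ip xx>0.\qedhere$$
\end{proof}

We also need to pass to limits in the measure. Let admissible measures
$\lambda_n$ converge weakly to $\nu$. A sequence $v_n\in H(\lambda_n)$, bounded
in $\|\cdot\|_P$, {\em converges weakly} to $v\in H(\nu)$ if
$\ip{v_n}{x}\to\ip vx$ for all $x\in E$. Every bounded sequence has a weakly
convergent subsequence, and the norm is lower semicontinuous.

A flag $Q$ determines a complete flag in $P$ by projection. It also determines
a lift $\tilde x$, in the largest space of $Q$, of each $x\in P$, and these
satisfy $\|\tilde x\|_P^2\le2\ip xx$. We say that flags {\em converge} if their
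projections converge and these lifts converge weakly. Every sequence of flags
in the $H(\lambda_n)$ has a subsequence converging to a flag in $H(\nu)$.

\begin{lemma}\label{lemma:limit}
Let $g$ preserve $\nu$. Suppose either that the $\lambda_n$ are absolutely
continuous and $g$-invariant, or that $\lambda_n$ and $g\lambda_n$ are finitely
supported and admissible. Let $u_n:H(\lambda_n)\to H(g\lambda_n)$ be the
isometry induced by $g$. If flags $Q_n$ converge to $Q$, then $u_nQ_n$
converges to $\rho_\nu(g)Q$. In the first case, if the largest space of $Q_n$
is $u_n$-invariant, then that of $Q$ is invariant, and the eigenvalues on these
spaces converge up to a common rotation.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:key} to $g^{-1}$. For any $F$ and $\epsilon$ there
is a PL map $h$ so that, up to phase, both $\rho_\nu(g)^{-1}F$ and $u_n^{-1}F$
for large $n$ are within $\epsilon$ of $hF$. Taking $F$ to span $P$ shows that
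the $u_n$ are uniformly bounded. Fix the phases using one nonzero matrix
coefficient of $\rho_\nu(g)$. If $v_n$ converges weakly to $v$, it follows that
$\ip{u_nv_n}{x}=\ip{v_n}{u_n^{-1}x}$ converges to $\ip{\rho_\nu(g)v}{x}$. Apply
this to the lifts of a basis of $P$.
\end{proof}

\section{Invariant polarizations}\label{section:polarization}

\subsection{Existence}

\begin{proposition}\label{prop:polarization}
Let $\nu$ be a $G$-invariant, absolutely continuous admissible measure. Then
$G$ preserves a polarization of $H(\nu)$.
\end{proposition}
\begin{proof}
{\bf Step 1: an invariant measure on flags.}
Let $A$ consist of $n>k$ independent points with law $\nu/k$, and let
$\lambda_A$ give each of them mass $k/n$. Almost surely $\lambda_A$ is
admissible, and $\lambda_A\to\nu$ in probability. An equivariant marking, as in
Corollary~\ref{cor:marking}, transports one fixed flag to an equivariant flag
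$Q(A)$ in $H(\lambda_A)$.

When $\lambda_A$ is near $\nu$, we record a flag by its projection to $P$ and
by the pairings of the lifts of a basis of $P$ with the countably many neutral
loops. These data lie in a compact metrizable space independent of $n$. Pass to
a subsequence along which the law of $Q(A)$ converges. The limit $m$ is a
probability measure on the flags of $H(\nu)$. By Lemma~\ref{lemma:limit}, every
limit of the joint laws of $(Q(A),Q(gA))$ is carried by pairs
$(Q,\rho_\nu(g)Q)$. Since $Q(A)$ and $Q(gA)$ have the same law, $m$ is
$G$-invariant.

\medskip\noindent{\bf Step 2: from flags to polarizations.}
Suppose $G$ acts projectively, by isometries, on a measurable bundle of
separable Pontryagin spaces of index $p$, over a base with an invariant
probability measure. We claim that if there is an invariant measurable field of
flags, then there is one of polarizations. We use induction on $p$; for $p=0$
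there is nothing to prove.

The logarithms of the norms on the first line of the flag form an affine line
bundle. By Lemma~\ref{lemma:section} there is an invariant norm. Choose a unit
section $q$ of the line, and adjust the phases so that $q$ is invariant. The
action is now linear. Over the invariant set where $\ip qq>0$, apply the
induction hypothesis to $q^\perp$.

Where $\ip qq=0$, the whole flag lies in $q^\perp$. The induction hypothesis
applies to $q^\perp/\C q$, which has index $p-1$, and makes it a Hilbert bundle
with a unitary action. So the affine bundle $\{u:\ip uq=1\}/\C q$ has an
invariant section. The null vectors representing this section form an affine
line bundle, of the form $u+i\R q$, and this has an invariant section $u$ as
well. Now $u+q$ is positive, and $\{u,q\}^\perp\cong q^\perp/\C q$ has an
invariant polarization. Together they give the required field.

\medskip\noindent{\bf Step 3: conclusion.}
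Apply Step 2 to the constant bundle $H(\nu)$ over the space of flags, with the
measure $m$. We obtain an invariant probability measure on the polarizations of
$H(\nu)$. Some set of polarizations whose norms are uniformly comparable to
$\|\cdot\|_P$ has measure greater than $1/2$, and so meets all of its
translates. Thus $\rho_\nu(G)$ is bounded, and it preserves a polarization.
\end{proof}

\subsection{The spectrum}

For $p\ge1$ and $g\in G$, let $\Lambda_p(g)$ be the multiset of the $p$
eigenvalues of $g$ on a $G$-invariant polarization of $H((p+1)\mu)$. It lies on
the unit circle, and we consider it up to rotation. The next lemma shows that
it does not depend on the polarization.

\begin{lemma}\label{lemma:spectrum}
Let $u$ be an isometry of a Pontryagin space of index $p$. Let $Q,Q'$ be
invariant nonnegative subspaces of dimension $p$, and suppose the eigenvalues
on $Q$ have modulus $1$. Then $u$ has the same eigenvalues on $Q$ and $Q'$,
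counted with multiplicity.
\end{lemma}
\begin{proof}
Generalized eigenspaces for $z$ and $w$ are orthogonal unless $z\bar w=1$.
Suppose some $z$ has greater multiplicity on $Q'$ than on $Q$. The generalized
$z$-eigenspace of $Q'$, together with the other generalized eigenspaces of $Q$,
then spans a nonnegative subspace of dimension greater than $p$. This is
impossible.
\end{proof}

\begin{proposition}\label{prop:rigid}
Let $g\in G$, and let $\nu$ be any absolutely continuous $g$-invariant measure
of mass $p+1$. The eigenvalues of $\rho_\nu(g)$ on any invariant nonnegative
subspace of dimension $p$ are $\Lambda_p(g)$.
\end{proposition}
\begin{proof}
Suppose first that $\nu$ is invariant under a finite index subgroup $G'$
containing $g$. So is each $\nu_t=t\nu+(1-t)(p+1)\mu$, for $t\in[0,1]$. By
Proposition~\ref{prop:polarization}, $G'$ preserves a polarization $Q_t$ of
$H(\nu_t)$. By Lemmas~\ref{lemma:limit} and~\ref{lemma:spectrum}, the
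eigenvalues of $g$ on $Q_t$ depend continuously on $t$, up to rotation. Their
ratios are eigenvalues of $g$ in the unitary representation of $G'$ on
$\mathrm{End}(Q_t)$. There are finitely many such representations, so the
eigenvalues are constant up to rotation.

In general, Proposition~\ref{prop:profinite} expresses $\nu$ as a limit of
measures invariant under the subgroups $\langle g\rangle G_j$. Apply
Lemmas~\ref{lemma:limit} and~\ref{lemma:spectrum} once more.
\end{proof}

Call a multiset {\em constant} if all of its elements are equal.

\begin{proposition}\label{prop:two_disks}
Suppose $g\in G$ preserves each of two disjoint open disks, and $\Lambda_2(g)$
is constant. Then $g^2$ acts as the identity.
\end{proposition}
\begin{proof}
Let $V,V'$ be the disks, and write $\Lambda_p=\Lambda_p(g)$.

\medskip\noindent{\bf Step 1: $\Lambda_{a+b}$ is the union of a rotated copy of
$\Lambda_a$ and a rotated copy of $\Lambda_b$.}
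For integers $a\ge1$ and $b\ge0$, let $\nu$ be the multiple of $\mu|_V$ of mass
$a+1/2$, plus the multiple of $\mu|_{V'}$ of mass $b+1/2$. Then $H(\nu)$ has
index $a+b$. By Lemma~\ref{lemma:index}, $E(V)$ and $E(V')$ contain positive
subspaces $P$ and $P'$ of dimensions $a$ and $b$. Their sum is a polarization,
whose norm restricts to $\|\cdot\|_P$ on $E(V)$. So the closure $H_V$ of $E(V)$
is a Pontryagin space of index $a$. Neither this space nor the projective
action of $g$ on it depends on $b$.

Let $Q\subset H_V$ be an invariant nonnegative subspace of dimension $a$.
Taking $b=0$ in Proposition~\ref{prop:rigid} shows that its eigenvalues are
$\Lambda_a$. For $b\ge1$ the same argument gives $Q'\subset H_{V'}$ with
eigenvalues $\Lambda_b$. The spaces $H_V$ and $H_{V'}$ are orthogonal and
nondegenerate. So $Q\oplus Q'$ is nonnegative of dimension $a+b$, and we apply
Proposition~\ref{prop:rigid} again.

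\medskip\noindent{\bf Step 2: $\Lambda_3(g^2)$ is constant.}
By Step 1, $\Lambda_3=\{1,1,z\}$ up to rotation. Suppose $z\ne1$. The multiset
$\Lambda_4$ contains $\Lambda_3$ and is a union of two constant pairs, so it is
$\{1,1,z,z\}$. The multiset $\Lambda_6$ is a union of three constant pairs, and
also of two copies of $\Lambda_3$, so it is $\{1,1,1,1,z,z\}$. Since
$\Lambda_5$ contains $\Lambda_4$ and is contained in $\Lambda_6$, it is
$\{1,1,1,z,z\}$. Removing a constant pair from $\Lambda_5$ must leave
$\Lambda_3$. So $\{1,z,z\}$ is a rotation of $\{1,1,z\}$, and $z^2=1$.

\medskip\noindent{\bf Step 3: conclusion.}
Now apply Step 1 to $g^2$. For $p\ge4$, the multiset $\Lambda_p(g^2)$ splits
into parts of sizes $p-1$ and $1$, and also into parts of sizes $p-2$ and $2$.
By induction all four parts are constant, and this forces $\Lambda_p(g^2)$ to
be constant. Thus $g^2$ acts as a scalar on a polarization of $H(k\mu)$ for
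every $k$. By Lemma~\ref{lemma:displacement} it displaces no open disk, and so
it is the identity.
\end{proof}

\section{Proof of the theorems}\label{section:proof}

\begin{proof}[Proof of Theorem A]
Passing to a subgroup of index at most $2$, we are in the situation of
Convention~\ref{convention:G}. By Proposition~\ref{prop:polarization}, $G$
preserves a polarization of $H(3\mu)$, which has dimension $2$. This gives a
homomorphism $G\to\mathrm{PU}(2)=\SO(3)$. Its kernel $G_0$ has finite index.

Let $g\in G_0$. By Theorem~\ref{theorem:no_pA} we may apply
Proposition~\ref{prop:trichotomy}. Every power of $g$ acts as a scalar on the
polarization. So case (2) is excluded by Lemma~\ref{lemma:displacement}, and
case (3) by Proposition~\ref{prop:two_disks}. Hence $g^3$ acts as the identity.
The image of $G_0$ is therefore a finitely generated group of exponent dividing
$3$, and such a group is finite by Burnside's theorem.
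\end{proof}

\begin{proof}[Proof of Theorem B]
If $S$ is not orientable, each homeomorphism has a unique
orientation-preserving lift to the orientation cover. So we may assume $S$ is
orientable. A lattice as in (2) has property (T), and it has finite image in
the mapping class group by Farb--Masur \cite{Farb_Masur}. It remains to prove
(1). We may assume that $S\ne S^2$, and that every element of $G$ is isotopic
to the identity. Let $W$ be the interior of $S$, and let $\mu$ be the
normalized restriction of the area to $W$. The universal cover $\tilde W$ is a
plane.

After passing to finite index, the action lifts to $\tilde W$ and commutes with
the deck group. Indeed, if $\pi_1W$ has trivial center then each element has a
unique lift with this property. Otherwise $S$ is an annulus or a torus. Then
the mean displacement of a lift defines a homomorphism from $G$ to $\R/\Z$ or
$\R^2/\Z^2$. On its kernel, which has finite index, we take the lifts of mean
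displacement zero.

The group $\pi_1W$ is free or free-by-cyclic. By Lemma~\ref{lemma:section}
there is an equivariant measurable section $\sigma:W\to\tilde W$. Add the deck
translates of $\sigma_*\mu$, with positive weights of sum $1$. The result is a
$G$-invariant probability measure on $\tilde W$ with full support and no atoms.
Apply Theorem A to the one-point compactification of $\tilde W$.
\end{proof}

\section{Limits of the method}

The invariant area is used at every stage, and we say nothing about actions
without one. Some such hypothesis is necessary in Theorem A, since
$\mathrm{SL}_3(\Z)$ acts faithfully on the sphere of rays in $\R^3$. Whether a
lattice in $\mathrm{SL}_n(\R)$, $n\ge4$, can have an infinite action by
homeomorphisms on a compact surface is not settled here.

The hypothesis on the mapping class group in Theorem B(1) is used only to lift
the action to the plane. It holds automatically for the torus and for planar
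surfaces, whose mapping class groups are virtually iterated extensions of free
groups. We do not remove it in higher genus.

\end{document}
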